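\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal{T}}
\newcommand{\QF}{\mathcal{QF}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Mod}{\mathrm{Mod}}
\DeclareMathOperator{\tr}{tr}

\title[Polynomially many eigenvalues]{Polynomially Many Eigenvalues Determine a Generic Hyperbolic Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $A$ with the following property. A closed hyperbolic surface of genus $g$ and systole at least $\epsilon\le1$ is determined by its first $(g/\epsilon)^A$ Laplace eigenvalues up to finitely many possibilities. It is determined by them up to isometry unless it lies in a set of positive codimension in moduli space. These are quantitative forms of the theorems of McKean and Wolpert. That some finite number of eigenvalues suffices was shown by Buser and Courtois, by an argument that gives no bound. In the proof we extend the equations for the eigenvalues to quasi-Fuchsian space and show with the trace formula that their complex solutions are exponentially close to being real. The solutions are therefore isolated, and they can be followed along a path to a surface for which the inverse problem is solved directly.
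\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a hyperbolic surface, by which we always mean a closed connected orientable surface with a metric of curvature $-1$. The Laplace operator of $X$ has eigenvalues
$$
0=\lambda_0(X)<\lambda_1(X)\le\lambda_2(X)\le\ldots,
$$
listed with multiplicity. Marked hyperbolic surfaces of genus $g$ form the Teichm\"uller space $\T=\T_g$, a real analytic manifold of dimension $6g-6$. We write $\T^\epsilon$ for the set of surfaces in $\T$ that have no closed geodesic shorter than $\epsilon$.

The spectrum does not always determine the surface \cite{Vi,Su}, but three classical theorems say that it nearly does.
\begin{itemize}
\item Only finitely many surfaces have a given spectrum (McKean \cite{McK}).
\item Outside a proper real analytic subset of $\T$, the spectrum determines the surface up to isometry (Wolpert \cite{W1}).
\item There is a number $m(g,\epsilon)$ such that two surfaces in $\T^\epsilon$ with the same first $m(g,\epsilon)$ eigenvalues are isospectral (Buser and Courtois \cite{BC}).
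\end{itemize}
By the third theorem, finitely many eigenvalues suffice in the first two. Its proof rests on the stabilization of a decreasing chain of analytic sets and does not say how many. The purpose of this article is to show that polynomially many are enough.

\begin{theorem}\label{main}
There is an absolute constant $A$ such that the following holds for all $g\ge2$, all $0<\epsilon\le1$ and all integers $N\ge(g/\epsilon)^A$. For $X\in\T_g^\epsilon$ let $\mathcal I_N(X)$ be the set of isometry classes of hyperbolic surfaces $Y$, of any genus and any systole, such that
$$
\lambda_j(Y)=\lambda_j(X),\qquad 1\le j\le N .
$$
\begin{enumerate}
\item[(a)] The set $\mathcal I_N(X)$ is finite for every $X\in\T_g^\epsilon$.
\item[(b)] The set $\mathcal I_N(X)$ consists of $X$ alone for all $X\in\T_g^\epsilon$ outside a closed subanalytic set of dimension less than $6g-6$.
\end{enumerate}
\end{theorem}

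The exceptional set in (b) is nowhere dense and has measure zero. The dependence on $g$ is optimal apart from the value of the exponent. Indeed, the map $(\lambda_1,\ldots,\lambda_N)$ is analytic and of locally constant rank on an open dense subset of $\T$, so both statements fail for $N<6g-6$.

\subsection{Organization of the article and results}
In Section \ref{sec:prelim} we recall the trace formula and extend lengths and low eigenvalues holomorphically to a neighbourhood of $\T^\epsilon$ in quasi-Fuchsian space. The width of this neighbourhood is a negative power of $N$.

Section \ref{sec:lengths} contains the main estimate. If a point of the neighbourhood has the same low eigenvalues as a real surface, then their short geodesics have the same lengths up to an error $\exp(-N^c)$. It follows that the point is real up to an error of the same kind (Theorem \ref{match}). For two real surfaces this is a quantitative form of Huber's theorem (Corollary \ref{huber}).

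A complex analytic set of positive dimension cannot stay so close to the real locus. In Section \ref{sec:finite} we deduce part (a) from this.

In Section \ref{sec:model} we construct in each genus one surface $X_*$ that is determined, in a stable way, by the lengths of its geodesics up to $O(\log g)$. In Section \ref{sec:generic} we join an arbitrary surface to $X_*$ by a path of length $O(\log(g/\epsilon))$. Branches of complex solutions continue along the whole path, and at $X_*$ only the trivial ones exist. This gives part (b).

The appendices contain two estimates whose dependence on the genus has to be controlled: one for the holomorphic family of Laplace operators, and one for the variation of the lengths of short geodesics.

\subsection{Discussion}
To our knowledge no bound, polynomial or otherwise, was known for the number of eigenvalues in either part of Theorem \ref{main}. The closest earlier result is the theorem of Buser and Courtois, see also \cite[Chapter 14]{Bu}. Its counterpart for the length spectrum \cite[Theorem 10.1.4]{Bu} is not quantitative either, as Parlier points out in \cite{Pa}. Parlier proves that at most $g^{154g}$ surfaces share a given full spectrum, and that the length spectrum can be found by asking at most $g^{154g}$ adaptively chosen questions. He also shows that a marked surface is determined by lengths and twists of curves of length $O(\log g)$. Proposition \ref{rigid} below is an infinitesimal and quantitative statement of the same kind.

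Passing to a surface with a very short pants decomposition is an idea from Wolpert's proof \cite{W1}; see also \cite[Chapter 10]{Bu} and the recent account \cite{BLS}. In those proofs one continues identities between length functions, which hold on all of $\T$. Finitely many eigenvalues give only approximate information on lengths, so we continue the solutions of the eigenvalue equations themselves. A holomorphic extension of the Laplace operator to a neighbourhood of the Fuchsian locus was constructed by Kim \cite{Ki}. Strohmaier and Uski \cite{SU} use the monotonicity of the geodesic term in the heat trace, and they use the heat trace to certify that a list of eigenvalues is complete. We use these two devices in Lemmas \ref{genus} and \ref{complete}. The logarithmic length of our paths comes from a theorem of Rafi and Tao \cite{RT}.

We do not prove that the finitely many surfaces in $\mathcal I_N(X)$ are isospectral when $X$ is exceptional. Thus the conclusion of Buser and Courtois is obtained with a polynomial bound outside the exceptional set, and a bound for $m(g,\epsilon)$ that is valid without exceptions remains open. We have not computed $A$.

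\section{Hyperbolic surfaces and their complex deformations}\label{sec:prelim}

We fix $g\ge2$ and $0<\epsilon\le1$ and put $Q=g/\epsilon\ge2$. The letters $C$ and $c$, and the constants in $O(\cdot)$, are absolute. Let $d$ be the Teichm\"uller distance and $\Mod$ the extended mapping class group. The orbits of $\Mod$ in $\T$ are the isometry classes, and $\T^\epsilon/\Mod$ is compact \cite{Mu}.

We use a parameter $R\ge Q^{A_0}$, where $A_0$ is a sufficiently large absolute constant. Thus any fixed expression $CQ^C$ may be assumed smaller than any fixed positive power of $R$. We put
$$
L=\tfrac1{50}\log R,\qquad \rho=R^{-10},\qquad \eta=e^{-\sqrt R}.
$$

\subsection{The trace formula}
Closed geodesics are unoriented and need not be primitive. Let $w_\gamma=1/k$ if $\gamma$ is the $k$-th iterate of a primitive geodesic. We encode the length spectrum in the measure
$$
\nu_X=\sum_\gamma w_\gamma\,\delta_{\ell_\gamma(X)} .
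$$
For a signed measure $\sigma$ on $[0,\infty)$ let $\|\sigma\|_L$ be the supremum of $|\int f\,d\sigma|$ over all $1$-Lipschitz functions $f$ with $|f|\le1$ that vanish on $[L,\infty)$. By \cite[Lemma 6.6.4]{Bu} and the collar theorem,
\begin{equation}\label{count}
\#\{\gamma:\ell_\gamma(X)\le x\}\le CQe^x,\qquad X\in\T^\epsilon .
\end{equation}

Let $F$ be an even entire function with Gaussian decay in horizontal strips, and let $h(r)=\int F(x)e^{irx}dx$. With $\lambda_j=\frac14+r_j^2$, the Selberg trace formula \cite[Chapter 9]{Bu} reads
\begin{equation}\label{stf}
\sum_jh(r_j)=(g-1)\int_{\mathbb R}rh(r)\tanh(\pi r)\,dr+\int\frac{xF(x)}{\sinh(x/2)}\,d\nu_X(x).
\end{equation}
For the heat trace $\theta_X(t)=\sum_je^{-t\lambda_j}$ it gives $te^{t/4}\theta_X(t)=(g-1)I(t)+G_X(t)$, where
$$
I(t)=\int_0^\infty\frac{\pi e^{-tr^2}}{\cosh^2\pi r}\,dr,\qquad
G_X(t)=\sqrt{\frac t{4\pi}}\int\frac{xe^{-x^2/4t}}{\sinh(x/2)}\,d\nu_X(x).
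$$
We have $1-t/12\le I(t)\le1$, and $G_X(t)/\sqrt t$ is increasing. Hence every hyperbolic surface satisfies
\begin{equation}\label{doubling}
\theta_X(t/2)\le3\theta_X(t),\qquad 0<t\le1 .
\end{equation}
For $X\in\T^\epsilon$, $t\le1$ and $\lambda\ge1$ we obtain from \eqref{count}
\begin{equation}\label{heat}
G_X(t)\le CQe^{-\epsilon^2/8t},\qquad\theta_X(t)\le CQ/t,\qquad\#\{j:\lambda_j\le\lambda\}\le CQ\lambda .
\end{equation}

\begin{lemma}\label{genus}
Let $X\in\T^\epsilon$ and let $Y$ be any hyperbolic surface with the same eigenvalues as $X$ in $[0,R^2]$. Then $Y$ has genus $g$ and systole at least $\epsilon/2$.
\end{lemma}

\begin{proof}
Let $1/R\le t\le4/R$. On both surfaces the eigenvalues above $R^2$ contribute at most $e^{-tR^2/2}\theta(t/2)\le3e^{-R/2}\theta(t)$ to $\theta(t)$, by \eqref{doubling}. So $\theta_Y(t)=(1+O(e^{-R/2}))\theta_X(t)$. If $g'$ is the genus of $Y$, then \eqref{heat} gives
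$$
G_Y(t)=(g-g')I(t)+O(Qe^{-\epsilon^2/8t}).
$$
Now $G_Y\ge0$ implies $g'\le g$, and $G_Y(4/R)\ge2G_Y(1/R)$ implies $g'\ge g$. Therefore $G_Y(1/R)\le CQe^{-\epsilon^2R/8}$. A primitive geodesic shorter than $\epsilon/2$ would contribute at least $cR^{-1/2}e^{-\epsilon^2R/16}$ to $G_Y(1/R)$, which is too much.
\end{proof}

\subsection{Quasi-Fuchsian space}
Let $\QF=\T\times\overline\T$, where the bar denotes the conjugate complex structure, and let $d$ also denote the maximum of the distances in the two factors. We identify $\T$ with the diagonal and call its points \emph{real}. The group $\Mod$ acts on $\QF$ by holomorphic isometries; orientation reversing elements exchange the factors.

For $X\in\T$ let $E_X$ be the space of harmonic Beltrami differentials with the supremum norm. By the Ahlfors--Weill theorem, the open unit ball of $E_X$ is a holomorphic chart of $\T$ centred at $X$. By the standard bound for the Schwarzian derivative, this chart contains every $Y$ with $\tanh d(X,Y)<1/3$, and the coordinate of $Y$ has norm at most $3\tanh d(X,Y)$; see \cite{Le}. So the unit ball of $E_X\times\overline{E_X}$, with the maximum norm $|z|$, is a chart of $\QF$. For $|z|,|z'|\le1/2$ we have
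$$
\tfrac13|z|\le d(X,z)\le2|z|,\qquad d(z,z')\le C|z-z'| .
$$
The real points form a real subspace, which we identify with $E_X$. Each $z$ can be written as $x+iy$ with $x,y$ real and $|x|,|y|\le|z|$.

By simultaneous uniformization \cite{Be}, the points of $\QF$ are marked quasi-Fuchsian groups. These are purely loxodromic, so each $\ell_\gamma$ extends to a holomorphic function on $\QF$ with positive real part. The Schwarz lemma gives
\begin{equation}\label{schwarz}
|\ell_\gamma(z)-\ell_\gamma(X)|\le4|z|\,\ell_\gamma(X),\qquad|z|\le1/2 .
\end{equation}

The next two statements are proved in the appendices.

\begin{lemma}\label{family}
For every $X\in\T$ there is a holomorphic family of operators $\Delta_z:H^2(X)\to L^2(X)$, $|z|<c$, such that
$$
\|(\Delta_z-\Delta_0)(\Delta_0+1)^{-1}\|\le C|z| .
$$
For real $z$ it is the Laplace operator of a hyperbolic metric that represents the point $z$ and depends analytically on $z$.
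\end{lemma}

\begin{proposition}\label{rigid}
There is an absolute constant $A_1$ such that for all $X\in\T^\epsilon$ and $\mu\in E_X$ there is a closed geodesic $\gamma$ with
$$
\ell_\gamma(X)\le A_1\log Q,\qquad|d\ell_\gamma(\mu)|\ge Q^{-A_1}\|\mu\|_\infty .
$$
\end{proposition}

\subsection{Eigenvalues at complex points}
Let
$$
\U=\{Y\in\QF:d(Y,\T^{\epsilon/4})<\rho\},\qquad\K=\{Y\in\QF:d(Y,\T^{\epsilon/2})\le\eta\}.
$$
Then $\K\subset\U$, and $\K$ is the $\Mod$-orbit of a compact set. A \emph{centre} for $Y\in\U$ is a surface $X_0\in\T^{\epsilon/4}$ with $d(X_0,Y)<\rho$. In the chart at a centre, $Y$ has a coordinate with $|z|<3\rho$.

Let $X_0\in\T^{\epsilon/4}$ and $|z|<100\rho$. If $z$ is real, it lies in $\T^{\epsilon/8}$. By Lemma \ref{family} and the Neumann series, the spectrum of $\Delta_z$ in the disc $|\lambda|\le2R^3$ lies within $R^{-6}$ of the spectrum of $X_0$. We call $\Lambda\in[1,2R^3]$ a \emph{cut-off} for $X_0$ if its distance from the spectrum of $X_0$ is at least $R^{-5}$. By \eqref{heat}, $X_0$ has at most $R^4$ eigenvalues below $3R^3$. So every unit interval in $[1,2R^3]$ contains a common cut-off for any two surfaces in $\T^{\epsilon/4}$.

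If $\Lambda$ is a cut-off, the Riesz projection of $\Delta_z$ for the circle $|\lambda|=\Lambda$ is holomorphic in $z$ and has constant rank. Thus for every entire function $f$ the sum
$$
\tr_\Lambda f(z)=\sum_{|\lambda|<\Lambda}f(\lambda)
$$
over the eigenvalues of $\Delta_z$, with algebraic multiplicity, is holomorphic for $|z|<100\rho$. The same holds for the coefficients of the monic polynomial with these eigenvalues as roots.

Suppose that $X_0$ and $X_1$ are two centres for $Y$, and choose a common cut-off $\Lambda>R^3$. The two polynomials are holomorphic on the connected set $\{d(\cdot,X_1)<\rho\}$ and agree at its real points, so they agree at $Y$. The \emph{eigenvalues of $Y\in\U$} in the disc $|\lambda|\le R^3$ are therefore well defined, and they are invariant under $\Mod$. We say that $Y$ \emph{has} a list of numbers in this disc as eigenvalues if each of them occurs with at least the multiplicity it has in the list. This means that one polynomial divides another, so it is a complex analytic condition on $Y$ and the list.

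\section{From eigenvalues to lengths}\label{sec:lengths}

We apply the trace formula at real points only. The following lemma carries the resulting estimates to complex points.

\begin{lemma}\label{two}
Let $H$ be holomorphic with $|H|\le M$ for $|z|<100\rho$, and suppose that $|H|\le\delta\le M$ at the real points of this ball. Then $|H(z)|\le\sqrt{M\delta}$ for $|z|\le10\rho$.
\end{lemma}

\begin{proof}
Write $z=x+iy$ and apply the two constants theorem to $\zeta\mapsto H(x+\zeta y)$ on the upper half of the disc $|\zeta|<9$. The harmonic measure of the diameter at $\zeta=i$ is $1-\frac4\pi\arctan\frac19>\frac12$.
\end{proof}

\begin{lemma}\label{complete}
Let $X\in\T^\epsilon$ and suppose that $Y\in\U$ has the eigenvalues of $X$ in $[0,10R^2]$ as eigenvalues. Then $X$ and $Y$ have the same eigenvalues, with the same multiplicities, in the disc $|\lambda|\le R^2$.
\end{lemma}

\begin{proof}
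We work in the chart at a centre for $Y$, with a cut-off $\Lambda\in[9R^2,10R^2]$. Put $t=R^{-3/2}$, $f(\lambda)=e^{-t\lambda}$ and $H(z)=\tr_\Lambda f(z)-\theta_X(t)$. Then $|H|\le R^5$.

On a surface in $\T^{\epsilon/8}$ the eigenvalues $\lambda\ge\Lambda$ contribute at most $e^{-0.9t\Lambda}\theta(t/10)\le e^{-8\sqrt R}$ to $\theta(t)$. By \eqref{heat}, the heat traces of two such surfaces differ by much less than this. Hence $|H|\le2e^{-8\sqrt R}$ at real points, and $|H(Y)|\le e^{-3\sqrt R}$ by Lemma \ref{two}.

Consider the eigenvalues of $Y$ in $|\lambda|<\Lambda$ that remain after those of $X$ have been removed. The sum of $e^{-t\lambda}$ over them has modulus at most $2e^{-3\sqrt R}$. Since $|\mathrm{Im}\,\lambda|\le R^{-6}$, each term has real part at least $\frac12e^{-t|\lambda|}$. So none of them has $|\lambda|\le R^2$.
\end{proof}

Next we express moments of the length spectrum by finitely many eigenvalues. Put $m=R^{1/40}$. By \eqref{count}, a surface in $\T^{\epsilon/8}$ has at most $m/2$ closed geodesics of length at most $L+3$. For $X_0\in\T^{\epsilon/4}$ we call $b\in(0,L+2]$ \emph{admissible} if its distance from the support of $\nu_{X_0}$ is at least $R^{-1/30}$. In the chart at $X_0$ we then define
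$$
M_{k,b}(z)=\sum_{\ell_\gamma(X_0)<b}w_\gamma\,\ell_\gamma(z)^{2k}.
$$

\begin{lemma}\label{moments}
For $0<b\le L+2$ and each integer $0\le k\le m$ there are an entire function $f_{k,b}$ and a number $c_{k,b}$, depending only on $k,b,g,R$, with the following property. If $X_0\in\T^{\epsilon/4}$, if $b$ is admissible for $X_0$ and if $\Lambda\in[R^2-1,R^2]$ is a cut-off for $X_0$, then
$$
|M_{k,b}(z)+c_{k,b}-\tr_\Lambda f_{k,b}(z)|\le\exp(-R^{4/5}),\qquad|z|\le10\rho .
$$
\end{lemma}

\begin{proof}
Let
$$
\chi(x)=\sqrt{R/\pi}\int_{-b}^be^{-R(x-s)^2}ds,\qquad F(x)=x^{2k}\,\frac{\sinh(x/2)}x\,\chi(x),
$$
and let $h$ be the Fourier transform of $F$. Put $f_{k,b}(\frac14+r^2)=h(r)$, and let $c_{k,b}$ be the first term on the right of \eqref{stf}. For real $u$ and $v$ we have
$$
|\chi(u)-\mathbf 1_{[-b,b]}(u)|\le e^{-R(|u|-b)^2},\qquad|\chi(u+iv)|\le e^{Rv^2}\chi(u).
$$
Put $E=\exp(R^{1/20})$, which is larger than $\exp(Cm\log R)$. Then
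$$
\int|F(u+iv)|\,e^{|u|}du\le Ee^{Rv^2},\qquad|v|\le1 .
$$
With $v=0$ this gives $|h(r)|\le E$ for $|\mathrm{Im}\,r|\le1$. Moving the contour to $v=\pm1/4$ gives $|h(r)|\le Ee^{-|r|/8}$ for real $r$ with $|r|\ge R/2$.

Let $H=M_{k,b}+c_{k,b}-\tr_\Lambda f_{k,b}$. The eigenvalues that occur have $|\mathrm{Im}\,r|\le1$, so $|H|\le E^2$ for $|z|<100\rho$. Now let $z$ be real. By \eqref{schwarz}, each $\ell_\gamma(z)$ lies on the same side of $b$ as $\ell_\gamma(X_0)$, at distance at least $\frac12R^{-1/30}$ from $b$. So \eqref{stf}, \eqref{count} and \eqref{heat} give
$$
|H(z)|\le\sum_{\lambda_j>\Lambda}|h(r_j)|+\sum_\gamma\ell_\gamma^{2k}e^{-R(\ell_\gamma-b)^2}
\le Ee^{-R/20}+E\exp(-\tfrac18R^{14/15}).
$$
The claim follows from Lemma \ref{two}.
\end{proof}

The errors in the moments are so small that the individual lengths can be recovered, as in Prony's method, even when they are very close to each other.

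\begin{theorem}\label{match}
Suppose that $X\in\T^\epsilon$ and $Y\in\U$ have the same eigenvalues in the disc $|\lambda|\le R^2$. Let $X_0$ be any centre for $Y$, let $x+iy$ be the coordinate of $Y$, and let $Y'\in\T$ be the point with coordinate $x$. Then
$$
|y|\le2R\eta^2,\qquad d(Y,Y')\le\eta,\qquad Y'\in\T^{\epsilon/2},\qquad\|\nu_X-\nu_{Y'}\|_L\le\eta .
$$
In particular $Y\in\K$.
\end{theorem}

\begin{proof}
Choose $b\in[L+1,L+2]$ admissible for both $X$ and $X_0$, and a common cut-off in $[R^2-1,R^2]$. Consider the signed measure
$$
\sigma=\sum_{\ell_\gamma(X)<b}w_\gamma\,\delta_{\ell_\gamma(X)^2}-\sum_{\ell_\gamma(X_0)<b}w_\gamma\,\delta_{\ell_\gamma(Y)^2}
$$
on $\mathbb C$, and let $p_1,\ldots,p_n$, $n\le m$, be the points that occur in the two sums. Lemma \ref{moments}, applied in the charts at $X$ and at $X_0$, shows that $|\int p^kd\sigma(p)|\le2\exp(-R^{4/5})$ for $0\le k\le m$. With $B(\zeta)=\prod_i(\zeta-p_i)$ we have
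$$
\int\frac{d\sigma(p)}{\zeta-p}=\frac1{B(\zeta)}\int\frac{B(\zeta)-B(p)}{\zeta-p}\,d\sigma(p).
$$
Let $\Omega$ be the union of the open discs of radius $\eta^3$ about the $p_i$, and let $\zeta\in\partial\Omega$. The last integrand is a polynomial in $p$ of degree less than $m$, with coefficients bounded by $\exp(R^{1/20})$. Moreover $|B(\zeta)|\ge\eta^{3m}=\exp(-3R^{21/40})$. So the left hand side is at most $\exp(-\frac12R^{4/5})$ in modulus on $\partial\Omega$. By the residue theorem, $|\sigma(\Omega')|\le\eta^3$ for every component $\Omega'$ of $\Omega$.

Each component has diameter at most $2m\eta^3$, and all the lengths have real part at least $\epsilon/8$. We have thus divided the terms of the two sums into classes with two properties. Within a class, any two lengths differ by at most $\eta^2$, and the total weights coming from $X$ and from $Y$ differ by at most $\eta^3$. Every weight is at least $1/m$, so each class contains a length of $X$. Therefore
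\begin{equation}\label{nearreal}
|\mathrm{Im}\,\ell_\gamma(Y)|\le\eta^2,\quad\mathrm{Re}\,\ell_\gamma(Y)\ge\epsilon-\eta^2\qquad\text{if }\ell_\gamma(X_0)<b .
\end{equation}

By Proposition \ref{rigid} there is a geodesic $\gamma$ with $\ell_\gamma(X_0)\le L$ and $|d\ell_\gamma(y)|\ge|y|/R$, where the differential is taken at $X_0$. The number $\ell_\gamma(x)$ is real, so \eqref{schwarz} and Cauchy's estimates give
$$
\mathrm{Im}\,\ell_\gamma(x+iy)=d\ell_\gamma(y)+O(L\rho|y|).
$$
Together with \eqref{nearreal} this yields $|y|\le2R\eta^2$, and hence $d(Y,Y')\le\eta$. Replacing $Y$ by $Y'$ changes each length in the second sum by $O(LR\eta^2)$, and all other geodesics of $Y'$ are longer than $L$. The last two assertions now follow from \eqref{nearreal} and the properties of the classes.
\end{proof}

If $Y$ is real we can take $X_0=Y$. With $R=N^{1/3}$, Lemma \ref{genus} and \eqref{heat} then give the following finite version of Huber's theorem \cite{Hu}.

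\begin{corollary}\label{huber}
Let $X\in\T^\epsilon$, $N\ge Q^{3A_0}$ and $Y\in\mathcal I_N(X)$. Then $Y$ has genus $g$, and $\|\nu_X-\nu_Y\|_L\le\exp(-N^{1/6})$ for $L=\frac1{150}\log N$.
\end{corollary}

\section{Finiteness}\label{sec:finite}

\begin{proposition}\label{discrete}
Let $X\in\T^\epsilon$, and let $Z$ be a complex analytic subset of $\U$ all of whose points have the eigenvalues of $X$ in $[0,10R^2]$ as eigenvalues. Then $Z$ is discrete and contained in $\K$.
\end{proposition}

\begin{proof}
By Lemma \ref{complete}, Theorem \ref{match} applies to every point of $Z$. So $Z\subset\K$.

Suppose that $Y$ lies on an irreducible component $Z'$ of positive dimension. Choose $X_0\in\T^{\epsilon/2}$ with $d(X_0,Y)\le\eta$. In the chart at $X_0$, the ball $|z|<\rho/2$ lies in $\U$, and $X_0$ is a centre for each of its points. Hence all points $x+iy$ of $Z$ in this ball satisfy $|y|\le2R\eta^2$.

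For real $x$ let $q(x)$ be the square of the $L^2$-norm of the Beltrami differential $x$, and extend $q$ to a complex quadratic form. The mean value inequality and the value of the area give $R^{-1}|x|^2\le q(x)\le R|x|^2$. The holomorphic function $e^{-q(z)}$ has modulus $e^{q(y)-q(x)}$. At $Y$ we have $|z|\le3\eta$, so the modulus is at least $\exp(-9R\eta^2)$. At the points of $Z'$ with $|z|=\rho/4$ we have $|x|\ge\rho/5$, so the modulus is at most
$$
\exp\Big(4R^3\eta^4-\frac{\rho^2}{25R}\Big)<\exp(-9R\eta^2).
$$
This contradicts the maximum principle on $Z'\cap\{|z|\le\rho/4\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Take $R=Q^{A_0}$ and $N\ge R^3$, so that $\lambda_N(X)>10R^2$ by \eqref{heat}. Let $Z$ be the set of all points of $\U$ that have the eigenvalues of $X$ in $[0,10R^2]$ as eigenvalues. By Lemma \ref{genus}, every element of $\mathcal I_N(X)$ is represented by a real point of $Z$. The set $Z$ is invariant under $\Mod$, and by Proposition \ref{discrete} it is a closed discrete subset of $\K$. So it consists of finitely many orbits.
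\end{proof}

\section{A surface that is determined by its short geodesics}\label{sec:model}

\begin{proposition}\label{model}
There is an absolute constant $A_2$ such that the following holds for every $g\ge2$, with $L_*=A_2\log g$ and $\omega=\exp(-g^{A_2})$. There is a surface $X_*\in\T_g$, of systole at least $g^{-A_2}$, with two properties.
\begin{enumerate}
\item[(i)] If $Y\in\T_g$ and $\|\nu_Y-\nu_{X_*}\|_{L_*}\le\vartheta\le\omega$, then $d(\phi Y,X_*)\le\vartheta/\omega$ for some $\phi\in\Mod$.
\item[(ii)] There are finitely many intervals $J_i\subset(0,L_*)$, with positive endpoints at distance at least $g^{-A_2}$ from the support of $\nu_{X_*}$, such that the functions
$$
S_i=\sum_{\ell_\gamma(X_*)\in J_i}w_\gamma\,\ell_\gamma^2
$$
satisfy $\max_i|dS_i(\mu)|\ge\omega\|\mu\|_\infty$ for all $\mu\in E_{X_*}$.
\end{enumerate}
\end{proposition}

The statement becomes weaker as $A_2$ increases. For $g=2$ it is therefore enough to find some constants that work.

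\subsection{Genus two}
Choose $X_*$ outside Wolpert's exceptional set, and such that two length functions that agree at $X_*$ agree identically. This excludes only countably many proper analytic subsets. By Proposition \ref{rigid}, the differentials of finitely many functions $\ell_{\gamma_i}$ span the cotangent space at $X_*$. If $J_i$ is a small interval about $\ell_{\gamma_i}(X_*)$, then $S_i$ is a positive multiple of $\ell_{\gamma_i}^2$. This proves (ii). It also proves (i) for all $Y$ in some neighbourhood $W$ of $X_*$, because $(S_i)_i$ is an immersion there.

Suppose that $\|\nu_{Y_n}-\nu_{X_*}\|_n\le1/n$. Then the systoles of the $Y_n$ are bounded below. Every limit of the $Y_n$ in moduli space is isospectral to $X_*$, and hence isometric to it. So for large $A_2$ the hypothesis of (i) forces $Y\in\Mod\cdot W$.

\subsection{The construction for higher genus}
Let $g\ge3$ and $n=3g-3$. Take a connected trivalent graph on $2g-2$ vertices without loops or multiple edges, for example a cycle with its long diagonals. Number the edges from $1$ to $n$.

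Choose $x_1>\ldots>x_n$ in $[1,1.01]$ such that the numbers $2x_i+2x_j+x_k$ differ from each other by at least $g^{-20}$. Here $\{i,j\}$ is an unordered pair, and repeated indices are allowed. These are at most $n^6$ distinct integral linear forms, so a random choice succeeds with positive probability. In particular $x_i-x_{i+1}\ge g^{-20}$. Put
$$
\delta=g^{-K_1},\qquad\kappa=g^{-K_2},\qquad\ell_i=\delta\sqrt{x_i},
$$
where first $K_1$ and then $K_2$ is a sufficiently large absolute constant.

Glue pairs of pants according to the graph, along geodesics $\alpha_i$ of length $\ell_i$. On each side of $\alpha_i$ there is a seam that joins $\alpha_i$ to the longer of the two other boundary curves. We measure the twist $\tau_i$ as the signed distance between the feet of these two seams, and we call the surface $X(\tau)$. The reflections of the pants in their seams combine to an isometry from $X(\tau)$ to $X(-\tau)$. We define
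$$
X_*=X(\kappa,\ldots,\kappa).
$$

We need two facts about changes of these coordinates. By Bishop's theorem \cite{Bi}, two pairs of pants whose boundary lengths are at most $1$ and have logarithms differing by at most $h\le1$ are related by a $(1+Ch)$-quasiconformal map that is affine on the boundary. A change of the twists by at most $h$ is realized by shearing the collars. The Beltrami coefficient of the shear is $O(h)$, and it is holomorphic in the twists for $|\tau_i|<c$. So a small change $h$ of all the coordinates moves the surface by at most $g^{O(1)}h$, and it changes $\nu$ by at most $g^{O(1)}h$ on any interval $[0,O(\log g)]$.

\subsection{The short geodesics of $X(\tau)$}
As $\delta\to0$, the pants converge, away from the collars, to the thrice punctured sphere $\Gamma(2)\backslash\HH$. Hyperbolic elements of $\Gamma(2)$ have traces $\pm6,\pm10,\ldots$, and the traces $\pm6$ belong to the three figure eight geodesics. So the only closed geodesics shorter than $4$, other than iterates of the $\alpha_i$, are the three figure eights in each pair of pants. With $c_i=\cosh(\ell_i/2)$, their lengths $\ell$ satisfy \cite[Section 4.2]{Bu}
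\begin{equation}\label{eight}
\cosh(\ell/2)=2c_ic_j+c_k=3+\tfrac18\delta^2(2x_i+2x_j+x_k)+O(\delta^4),
\end{equation}
where $\alpha_i,\alpha_j,\alpha_k$ are the boundary curves. This much holds for any gluing pattern.

Now fix $i$. In each of the two pants adjacent to $\alpha_i$ there is a simple geodesic arc that meets $\alpha_i$ orthogonally at both ends. Let $D$ be the length of one of these arcs. Its ends lie at distance $u=\ell_i/4+e$ on either side of the foot of the chosen seam. If $\alpha_j$ and $\alpha_k$ are the other boundary curves and $\ell_j>\ell_k$, the formula for right angled pentagons gives
$$
\sinh(D/2)\sinh u=c_j,\qquad\sinh(D/2)\sinh(\ell_i/2-u)=c_k .
$$
Hence $D=2\log(8/\ell_i)+O(\delta^2)$ and $c\delta^3g^{-20}\le e\le C\delta^3$. Let $D',u',e'$ be the same quantities for the other arc.

Let $\F_i$ be the family of closed geodesics that are homotopic to a curve made of these two arcs and two segments of $\alpha_i$. Measured to the left, the two segments have signed lengths
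$$
t_1\in\tau_i+v+\ell_i\mathbb Z,\qquad t_2\in\tau_i-v+\ell_i\mathbb Z,\qquad\text{where }v=u'-u\ \text{ or }\ v=u'+u .
$$
Multiplying the four translation matrices, we find that the length $\ell$ of such a geodesic satisfies
\begin{equation}\label{cross}
\cosh\frac\ell2=P\cosh\frac{t_1+t_2}2+P'\cosh\frac{t_1-t_2}2,
\end{equation}
with $P=\cosh\frac D2\cosh\frac{D'}2$ and $P'=\sinh\frac D2\sinh\frac{D'}2$. There are two cases. Either $(t_1-t_2)/2=e'-e$ and $(t_1+t_2)/2\in\tau_i+\ell_i\mathbb Z$, or $|t_1-t_2|/2\ge e+e'$. Since $\kappa$ is much smaller than $e$ and $e'$, the shortest member $\beta_i$ of $\F_i$ on $X_*$ satisfies
\begin{equation}\label{beta}
\cosh(\ell_{\beta_i}/2)=P\cosh\kappa+P'\cosh(e-e').
\end{equation}
On $X_*$ all other members are longer by at least $g^{-O(1)}$. The members of the second kind are longer than $\ell_{\beta_i}(X_*)+g^{-O(1)}$ for every value of $\tau_i$.

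For every $\tau$ the shortest member of $\F_i$ has length $m_i+O(\delta^2)$, where $m_i=4\log(8/\ell_i)$. Note that $m_{i+1}-m_i\ge g^{-20}$ and $m_n-m_1\le0.02$.

Every closed geodesic that crosses some $\alpha_i$ and has length at most $m_n+1$ belongs to one of the families $\F_i$. Indeed, three crossings would require length $6\log(1/\delta)$ in the collars. The graph has no loops or multiple edges, so the geodesic crosses a single $\alpha_i$ exactly twice. It therefore consists of two arcs from $\alpha_i$ to itself. On $\Gamma(2)\backslash\HH$ the arcs from a cusp to itself have truncated lengths $\mathrm{const}+2\log k$, where $k=2,4,\ldots$ is a lower left matrix entry, and only the simple arc has $k=2$. So for small $\delta$ an arc that is not homotopic to the simple one is longer than it by at least $1.3$, and the geodesic would be longer than $m_n+1$.

\subsection{Proof of Proposition \ref{model} for $g\ge3$}
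Let $Y$ be as in (i). We call a quantity \emph{negligible} if it is at most $g^{O(g)}\vartheta$, with a constant that does not depend on $A_2$. For large $A_2$, negligible quantities are much smaller than all the powers of $g$ that occur below. We shall move $Y$ at most $n+1$ times by a negligible distance. Each move multiplies the bound for $\nu_Y-\nu_{X_*}$ by $g^{O(1)}$.

\smallskip
\emph{The lengths.} On $[0,3\delta/2]$ we have $\nu_{X_*}=\sum_i\delta_{\ell_i}$. A primitive geodesic has weight one, so $Y$ has no closed geodesic shorter than $0.9\delta$. Hence all its geodesics in this range are primitive, and for each $i$ exactly one of them has length negligibly close to $\ell_i$. By the collar theorem, these $n$ geodesics form a pants decomposition. We move $Y$ so that their lengths are exactly $\ell_i$.

\smallskip
\emph{The graph.} Subtract the iterates of these geodesics from both measures. On $[0,4)$ only the figure eights remain. By \eqref{eight} and the choice of the $x_i$, the length of a figure eight, known up to a negligible error, determines $\{i,j\}$ and $k$. So the same triples of curves bound pairs of pants in $Y$ and in $X_*$. After applying an element of $\Mod$, we have $Y=X(\tau)$ with $|\tau_i|\le\ell_i/2$.

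\smallskip
\emph{The size of the twists.} The geodesics that cross no $\alpha_i$ contribute equally to both measures, and we subtract them. On $[0,m_n+1]$ only the families $\F_i$ remain. Suppose that we have already arranged $\tau_j=\pm\kappa$ for $j<i$. The lengths in $\F_j$ depend only on $|\tau_j|$, so we may subtract these families as well. On both surfaces the smallest remaining length is that of the shortest member of $\F_i$. These two lengths therefore differ negligibly. By \eqref{cross}, \eqref{beta} and the remarks following them, $\cosh\tau_i-\cosh\kappa$ is negligible, and hence so is $|\tau_i|-\kappa$. We move $Y$ so that $\tau_i=\pm\kappa$. After $n$ steps we have $Y=X(\kappa s)$ with $s\in\{\pm1\}^n$.

\smallskip
\emph{The signs.} In this step the exponents in $g^{O(1)}$ do not depend on $K_2$. If $\alpha_i$ and $\alpha_j$ bound a common pair of pants, then some closed geodesic of $X(0)$ of length $O(\log(1/\delta))$ crosses both. Choose $b=O(\log g)$ larger than all these lengths and at distance at least $g^{-O(1)}$ from the support of $\nu_{X(0)}$. The function
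$$
\Phi(\tau)=\sum_{\ell_\gamma(X(0))<b}w_\gamma\,\ell_\gamma(X(\tau))
$$
is even because of the reflection. For $|\tau_i|\le\kappa$ it equals $\int_0^bx\,d\nu_{X(\tau)}(x)$, and no length comes close to $b$. So $\Phi(\kappa,\ldots,\kappa)-\Phi(\kappa s)$ is negligible.

Since the $\alpha_i$ are disjoint, Wolpert's formula \cite{W2} for the second twist derivatives of a primitive geodesic reads
$$
\frac{\partial^2\ell_\gamma}{\partial\tau_i\partial\tau_j}=\sum_{p\in\gamma\cap\alpha_i}\ \sum_{q\in\gamma\cap\alpha_j}\frac{\exp(l_1)+\exp(l_2)}{2(\exp(\ell_\gamma)-1)}\,\sin\theta_p\sin\theta_q .
$$
Here $\theta_p,\theta_q\in(0,\pi)$ are the angles of intersection, and $l_1,l_2$ are the lengths of the two segments of $\gamma$ between $p$ and $q$. The collar theorem gives $\sin\theta_p\ge\exp(-\ell_\gamma/2)$. Therefore all second derivatives $\Phi_{ij}(0)$ are non-negative, and $\Phi_{ij}(0)\ge g^{-O(1)}$ if $\alpha_i$ and $\alpha_j$ bound a common pair of pants. The functions $\ell_\gamma(X(\tau))$ extend holomorphically, with positive real part, to $|\tau_i|<c$. So the third derivatives of $\Phi$ are at most $g^{O(1)}$, and
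$$
\Phi(\kappa,\ldots,\kappa)-\Phi(\kappa s)\ge\frac{\kappa^2}2\sum_{i,j}\Phi_{ij}(0)(1-s_is_j)-\kappa^3g^{O(1)} .
$$
The graph is connected. If $s$ were not constant, the right hand side would be at least $\kappa^2g^{-O(1)}$, which is not negligible. So $s$ is constant and $X(\kappa s)$ is isometric to $X_*$. This proves (i).

\smallskip
\emph{The differentials.} For $i\le n$ let $J_i$ be a small interval about $\ell_i$. Let $J_{n+i}$ be an interval about $\ell_{\beta_i}(X_*)$ that lies below $m_n+1$ and contains the length of no other member of $\F_i,\ldots,\F_n$. By \eqref{count}, the endpoints can be chosen at distance at least $g^{-O(1)}$ from the support of $\nu_{X_*}$. Regard $(\ell_1,\ldots,\ell_n,\tau_1,\ldots,\tau_n)$ as coordinates near $X_*$. Then $S_i=\ell_i^2$, and $S_{n+i}-\ell_{\beta_i}^2$ does not depend on $\tau_i,\ldots,\tau_n$. The only twist on which $\ell_{\beta_i}$ depends is $\tau_i$. So the Jacobian of $(S_1,\ldots,S_{2n})$ at $X_*$ is triangular. Its entries are at most $g^{O(1)}$, and by \eqref{cross} its diagonal entries are at least $g^{-O(1)}$. Its inverse has norm at most $g^{O(g)}$. The coordinate vectors have norm at most $g^{O(1)}$ in $E_{X_*}$, and (ii) follows. \qed

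\section{Generic uniqueness}\label{sec:generic}

\subsection{Paths to $X_*$}
Rafi and Tao \cite[Theorem A]{RT} proved that for $\epsilon_0$ below the Margulis constant, the Teichm\"uller diameter of the $\epsilon_0$-thick part of moduli space is at most $C\log(g/\epsilon_0)$. So every $X\in\T^\epsilon$ is joined to a point of $\Mod\cdot X_*$ by a Teichm\"uller geodesic of length at most $D_0=C\log Q$. We denote this point again by $X_*$. We write the geodesic as $X_t$, $0\le t\le1$, with constant speed, starting at $X$ and with $X_1=X_*$. It is real analytic in $t$. By Wolpert's inequality \cite[Lemma 3.1]{W1} it lies in $\T^{\epsilon_1}$, where $\epsilon_1=e^{-2D_0}\epsilon\ge Q^{-C}$.

By Rellich's theorem \cite[Chapter VII]{Ka}, the eigenvalues of $X_t$ can be listed as real analytic functions $\mu_j(t)$, in general not in increasing order. In the chart at $X_t$ the path has speed at most $3D_0$, so Lemma \ref{family} gives $|\mu_j'|\le CD_0(1+\mu_j)$. Hence $1+\mu_j$ varies along the path by a factor of at most $e^{CD_0}\le Q^C$.

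From now on we use Sections \ref{sec:prelim}--\ref{sec:finite} with $\epsilon_1$ in place of $\epsilon$ and with $R=Q^{A_3}$. The absolute constant $A_3$ is chosen so large that
$$
R\ge(g/\epsilon_1)^{A_0},\qquad R\ge g^{50A_2},\qquad R\ge100\,e^{CD_0}.
$$
Let $\mathcal J$ be the finite set of indices $j$ such that $\mu_j(t)\le10R^2$ for some $t\in[0,1]$. Then $\mu_j(t)<R^3/2$ for all $j\in\mathcal J$ and all $t\in[0,1]$. Choose a connected open neighbourhood $V\subset\mathbb C$ of $[0,1]$ to which the path extends holomorphically with values in $\U$, and to which the $\mu_j$, $j\in\mathcal J$, extend with $|\mu_j|<R^3$. Define
$$
\Z=\{(t,Y)\in V\times\U:\ Y\text{ has the list }(\mu_j(t))_{j\in\mathcal J}\text{ as eigenvalues}\}.
$$
This is a $\Mod$-invariant complex analytic subset of $V\times\U$. By Proposition \ref{discrete}, its fibre $\Z_t$ over any $t\in[0,1]$ is discrete and contained in $\K$.

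\begin{lemma}\label{end}
For all $t\in[0,1]$ sufficiently close to $1$ we have $\Z_t=\Mod\cdot X_t$.
\end{lemma}

\begin{proof}
Take $t$ so close to $1$ that $d(X_t,X_*)\le\eta$ and $\|\nu_{X_t}-\nu_{X_*}\|_L\le\eta$. Let $Y\in\Z_t$. By Lemma \ref{complete}, $Y$ and $X_t$ have the same eigenvalues in $|\lambda|\le R^2$. By Theorem \ref{match} there is a real point $Y'$ with $d(Y,Y')\le\eta$ and $\|\nu_{Y'}-\nu_{X_*}\|_L\le2\eta$. We have $L_*\le L$ and $\eta\le\omega^{10}$, so Proposition \ref{model}(i) applies to $Y'$. After moving $Y$ by an element of $\Mod$, the coordinates $z_1$ of $Y$ and $z_2$ of $X_t$ in the chart at $X_*$ satisfy $|z_1|,|z_2|\le\eta^{1/2}$.

Let $b<b'$ be the endpoints of $J_i$. They are admissible for $X_*$, and $S_i=M_{1,b'}-M_{1,b}$. By Lemma \ref{moments} there is a function of the form $\tilde S_i=\tr_\Lambda f+\mathrm{const}$, with $\Lambda\le R^2$, such that $|\tilde S_i-S_i|\le2\exp(-R^{4/5})$ for $|z|\le10\rho$. It depends only on the eigenvalues in $|\lambda|\le R^2$, so
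$$
\tilde S_i(z_1)=\tilde S_i(z_2).
$$
For $|z|\le\eta^{1/2}$, Cauchy's estimates and \eqref{schwarz} give
$$
\|d\tilde S_i|_z-dS_i|_0\|\le C\rho^{-1}\exp(-R^{4/5})+R\eta^{1/2}\le\omega/4 .
$$
Integrating along the segment from $z_2$ to $z_1$, we obtain $|dS_i|_0(z_1-z_2)|\le\frac\omega4|z_1-z_2|$ for all $i$. The forms $dS_i|_0$ are real on real vectors, so Proposition \ref{model}(ii) gives $\max_i|dS_i|_0(z)|\ge\frac\omega2|z|$ for all complex $z$. Hence $z_1=z_2$.
\end{proof}

\begin{proposition}\label{path}
For all but finitely many $t\in[0,1]$ we have $\Z_t=\Mod\cdot X_t$.
\end{proposition}

\begin{proof}
The fibres over $[0,1]$ are discrete. So an irreducible component of $\Z$ that meets one of them is either a point, or a curve on which $t$ is not constant. By the identity theorem, the graphs $\{(t,\phi X_t):t\in V\}$, $\phi\in\Mod$, are components of the second kind. We call them trivial. Let $\Z'$ be the union of all non-trivial components of positive dimension. It is closed in $V\times\U$ and invariant under $\Mod$. Let $T$ be the set of $t\in[0,1]$ over which $\Z'$ has a point.

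The set $T$ is closed, because the fibres lie in $\K$, which is the orbit of a compact subset of $\U$. It is open in $[0,1]$, because a non-constant holomorphic function on an irreducible curve is an open map.

Suppose that a component of $\Z'$ contains a point $(1,Y)$. By openness it contains points $(t_k,Y_k)\to(1,Y)$ with real $t_k<1$. By Lemma \ref{end}, $Y_k=\phi_kX_{t_k}$ for large $k$. The action of $\Mod$ is properly discontinuous, so $\phi_k$ is constant along a subsequence. The component then meets a trivial one in a set that is not discrete, and the two coincide. This contradiction shows that $1\notin T$. Therefore $T$ is empty.

Every point of $\Z$ over $[0,1]$ that is not on a trivial component is thus an isolated point of $\Z$. These points form a closed discrete invariant subset of $[0,1]\times\K$, and so they lie in finitely many orbits.
\end{proof}

\subsection{Proof of Theorem \ref{main}(b)}
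The number $R=Q^{A_3}$ does not depend on the path. Let $N\ge R^4$, so that $\lambda_N>R^3$ on $\T^\epsilon$. Let $\mathcal B$ be the set of $X\in\T^\epsilon$ for which $\mathcal I_N(X)$ has more than one element.

Suppose that $X$ is an interior point of $\mathcal B$, and join it to $X_*$ as above. For all small $t$ there is a surface $Y\in\mathcal I_N(X_t)$ that is not isometric to $X_t$. By Lemma \ref{genus} it is represented by a point of $\U$, and this point lies in $\Z_t$. This contradicts Proposition \ref{path}. So $\mathcal B$ has empty interior.

Locally on $\T$, the functions $\lambda_1,\ldots,\lambda_N$ are ordered roots of a polynomial with real analytic coefficients, so they are subanalytic. The set $\T^\epsilon$ is semianalytic. By Lemma \ref{genus}, the surface $Y$ in the definition of $\mathcal B$ may be taken in a fixed compact semianalytic subset of $\T$. Locally in $X$, the condition $Y\notin\Mod\cdot X$ then involves only finitely many elements of $\Mod$. Hence $\mathcal B$ is subanalytic. A subanalytic set with empty interior has a subanalytic closure of positive codimension \cite{BM}. \qed

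\appendix

\section{The holomorphic family of Laplace operators}

\begin{proof}[Proof of Lemma \ref{family}]
Write the metric of $X$ as $\sigma^2dw\,d\bar w$. For $z=(\mu,\mu')\in E_X\times\overline{E_X}$ consider the complex symmetric tensor
$$
\mathbf g_z=\sigma^2(dw+\mu\,d\bar w)(d\bar w+\overline{\mu'}\,dw).
$$
It is holomorphic in $z$. For real $z$, that is for $\mu=\mu'$, it is a Riemannian metric in the conformal class defined by $\mu$.

We measure H\"older norms on unit balls in the universal cover $\HH$. By Cauchy's estimates, each covariant derivative of $\mathbf g_z-\mathbf g_0$ is $O(|z|)$. Define the curvature $K_z$ and the Laplace operator $D_z$ of $\mathbf g_z$ by the usual formulae, which are rational in $\mathbf g_z$ and its derivatives. For $|z|<c$ they are holomorphic in $z$. The function $K_z+1$ and the coefficients of $D_z-\Delta_0$ are $O(|z|)$ in $C^{0,1/2}$.

The metric $e^{2u}\mathbf g_z$ has curvature $-1$ if and only if
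$$
D_zu+K_z+e^{2u}=0 .
$$
The left hand side is a holomorphic map of $(z,u)$, $u\in C^{2,1/2}(X)$, with values in $C^{0,1/2}(X)$. It is bounded by an absolute constant on a ball of absolute radius. Its derivative with respect to $u$ at the origin is $\Delta_0+2$. The inverse of this operator is bounded by an absolute constant, by the maximum principle and the interior Schauder estimates on $\HH$. The implicit function theorem gives a solution $u_z=O(|z|)$ for $|z|<c$, which is holomorphic in $z$ and real for real $z$.

Put $\Delta_z=e^{-2u_z}D_z$. The required bound follows from Bochner's identity $\|\nabla^2f\|^2=\|\Delta_0f\|^2+\|\nabla f\|^2$.
\end{proof}

\section{Variation of the lengths of short geodesics}

\begin{proof}[Proof of Proposition \ref{rigid}]
Write $X=\Gamma\backslash\HH$ with $\Gamma\subset SL(2,\mathbb R)$. Let $f_s:\HH\to\HH$ be the normalized quasiconformal map with Beltrami coefficient $s\mu$, and let $\gamma_s=f_s\gamma f_s^{-1}$. A dot denotes the derivative at $s=0$. We identify traceless matrices with Killing fields on $\HH$; these fields are holomorphic. The vector field $W=\dot f$ satisfies
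$$
\bar\partial W=\mu,\qquad W-\gamma_*W=\xi(\gamma),\qquad\text{where }\xi(\gamma)=\dot\gamma\gamma^{-1}.
$$
For $p\in\HH$ let $|\cdot|_p$ be the Hilbert--Schmidt norm on $2\times2$ matrices after a conjugation that moves $p$ to $i$. Let $S_p(r)$ be the set of $\gamma\in\Gamma$ that move $p$ by at most $r$. For these, $|\gamma|_p^2\le2\cosh r$.

By comparing areas, some point of $X$ has at least $(\cosh r-1)/2g$ preimages in the ball of radius $r$ about $p$. So $S_p(2r)$ has at least this many elements. At most $4r/\epsilon+1$ of them lie in any one cyclic subgroup. Hence there is $r_0=C\log Q\ge2$ such that $S_p(r_0)$ always contains two elements $a,b$ that do not commute.

Let $\vartheta$ be the maximum of $|d\ell_\gamma(\mu)|$ over the closed geodesics of length at most $6r_0$. We write $O^*$ for any quantity of size at most $Q^C\vartheta$. Then $\tr\dot\gamma=O^*$ for $\gamma\in S_p(6r_0)$, and we have to show that $\|\mu\|_\infty=O^*$.

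\smallskip
\emph{Locally the deformation is almost a conjugation.} Put $(e_1,\ldots,e_4)=(1,a,b,ab)$. The matrix $T=(\tr e_ie_j)$ has determinant $-(\tr[a,b]-2)^2$. The commutator is hyperbolic with translation length at least $\epsilon$, so $|\tr[a,b]-2|\ge\epsilon^2/4$. Thus the $e_i$ form a basis of the matrix algebra, and $T$, $T^{-1}$, the basis and its dual basis are all bounded by $Q^C$. Define a linear map $\mathcal D$ on this algebra by $\mathcal De_i=\dot e_i$.

Let $\gamma\in S_p(4r_0)$ and write $\gamma_s=\sum_iy_i(s)e_{i,s}$. The coefficients are given by $y(s)=T(s)^{-1}(\tr\gamma_se_{j,s})_j$, so $\dot y=O^*$. Therefore
$$
\dot\gamma=\mathcal D\gamma+O^*,\qquad\gamma\in S_p(4r_0).
$$
Taking $\gamma=e_ie_j$, we see that the bilinear map $(u,v)\mapsto\mathcal D(uv)-(\mathcal Du)v-u(\mathcal Dv)$ has norm $O^*$. This bilinear map depends linearly on $\mathcal D$. It vanishes exactly when $\mathcal D$ is a derivation, and all derivations of the matrix algebra are inner. By linear algebra in a fixed finite dimensional space, $\mathcal D$ is within $O^*$ of an inner derivation. So there is a traceless matrix $A_p$ with
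\begin{equation}\label{cob}
|\xi(\gamma)-A_p+\gamma A_p\gamma^{-1}|_p=O^*,\qquad\gamma\in S_p(4r_0).
\end{equation}

\smallskip
\emph{Patching.} Since $\xi$ is a cocycle, the matrices in \eqref{cob} can be chosen so that $A_{\gamma p}=\gamma A_p\gamma^{-1}+\xi(\gamma)$ for all $\gamma\in\Gamma$. If $q$ is within distance $2$ of $p$, then \eqref{cob} holds for the $e_i$ at both points. So $A_p-A_q$ commutes with the basis up to $O^*$. As it is traceless, $|A_p-A_q|_p=O^*$.

Let $p$ run through the lifts of a maximal $\frac12$-separated subset of $X$. Take a $\Gamma$-equivariant smooth partition of unity $(\psi_p)$, subordinate to the unit balls about these points, with $\sum_p|\nabla\psi_p|\le Q^C$. The vector field
$$
W_0=W-\sum_p\psi_pA_p
$$
is $\Gamma$-invariant. On the unit ball about one of the points $p_0$ we have
$$
\mu-\bar\partial W_0=\sum_p(\bar\partial\psi_p)(A_p-A_{p_0})=O^* .
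$$
By Stokes' theorem the harmonic Beltrami differential $\mu$ is orthogonal to $\bar\partial W_0$ in $L^2(X)$. Hence $\|\mu\|_{L^2}\le\|\mu-\bar\partial W_0\|_{L^2}=O^*$. Finally $\|\mu\|_\infty\le C\epsilon^{-1}\|\mu\|_{L^2}$ by the mean value inequality.
\end{proof}

\end{document}
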